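# Non-Linear Stability and Instability of Wave Trains at the Eckhaus Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodic travelling waves of reaction-diffusion systems on the line whose wave number lies exactly on the Eckhaus boundary. The linear damping is then of fourth order and the non-linearity is relevant. We show that stability is decided by one number $\mu$, computed from the dispersion relations. The wave is asymptotically stable if $\mu<5/4$, and unstable if $\mu>5/4$. For $0\le\mu<5/4$ the perturbation need only be small in $L^\infty$. Both alternatives occur in the complex Ginzburg-Landau equation. The main tool is a maximum principle for a Riccati equation, which bounds the size of the Korteweg-de Vries solitons that a solution can contain.

## 1. Introduction and statement of results

This paper is concerned with marginally stable periodic travelling waves (wave trains) of systems

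$$\partial_tU=\mathsf D\,\partial_x^2U+f(U),\qquad x\in\mathbb R,\tag{1.1}$$

where $U$ is vector valued, $f$ is smooth, and $\mathsf D+\mathsf D^T>0$.

Inside the band of linearly stable wave numbers, the real part of the critical spectrum behaves like $-\xi^2$. Stability is then known, both for localized perturbations [CEE], [BK], [S], [JZ] and for bounded ones [dR].

On the long-wave edge of the band, the Eckhaus boundary, it behaves like $-\xi^4$. Eckmann and Wayne [EW] developed a scaling theory for such problems, sorted the non-linear terms into irrelevant, critical and relevant ones, and proposed a program for the real Ginzburg-Landau equation. Stability for that equation, under localized perturbations, was proved in [GSWZ]. There, reflection symmetry makes the worst term critical.

A travelling wave has no such symmetry, and the leading non-linearity is relevant. For the complex Ginzburg-Landau equation, the Korteweg-de Vries (KdV) equation is known to describe the dynamics over a finite time [HRS]. Bukieda [B] has treated the short-wave part of the stability boundary of this equation in two dimensions, and expects the methods of [GSWZ] to extend to the long-wave part. We shall see that, on the line, the answer depends on the parameters.

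Let $U_*$ be a wave train with wave number $k_*>0$. Let $L$ be the linearization in its rest frame, and let $L_\xi=e^{-i\xi x}Le^{i\xi x}$, $|\xi|\le k_*/2$, act on periodic functions. We assume:

**(H1)** Zero is an algebraically simple eigenvalue of $L_0$, and all other spectrum of the $L_\xi$ lies in $\operatorname{Re}\lambda<0$.

Then $U_*$ belongs to a smooth family of wave trains $U_k(kx-\omega(k)t)$, see [DSSS]. The linearized equations have solutions $e^{\lambda t+i\xi x}P(kx-\omega(k)t)$, with $P$ periodic and

$$\lambda(\xi,k)=-i\omega'(k)\xi-d(k)\xi^2+ib(k)\xi^3-a(k)\xi^4+\mathcal O(\xi^5).$$

A generic point of the Eckhaus boundary is described by:

**(H2)** At $k=k_*$ one has $d=0$, $a>0$, $b\ne0$ and $\omega''\ne0$.

**Definitions.** We set

$$\mu=-\frac{3\,b\,d'}{a\,\omega''}\bigg|_{k=k_*}.$$

Since the phase of a perturbed wave may drift, we measure the distance from the wave train locally:

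$$\operatorname{dist}(U)=\sup_{x_0}\ \inf_{\vartheta}\ \sup_{|x-x_0|\le2\pi/k_*}|U(x)-U_*(x+\vartheta)|.$$

The meaning of $\mu$ is the following. In suitable units, the perturbation $u$ of the local wave number formally obeys

$$u_t=-u_{xxx}+6uu_x-u_{xxxx}+\mu(u^2)_{xx}+\dots\tag{1.2}$$

Inserting the KdV soliton $-2\kappa^2\operatorname{sech}^2\kappa x$ into the $L^2$ balance gives $\dot\kappa=\frac{128}{105}(\mu-\frac54)\kappa^5$. Formal computations of this kind are classical, see [J] for the Eckhaus instability. Our main result is that this balance for one soliton decides the stability of the wave train.

**Theorem 1.1.** *Assume (H1) and (H2).*

*i) If $0\le\mu<5/4$, there are $\gamma,C>0$ such that every solution with $\varepsilon=\|U(0)-U_*\|_{L^\infty}$ sufficiently small is global and satisfies*
$$\operatorname{dist}(U(t))\le C(\varepsilon^{-1}+t)^{-\gamma}.$$

*ii) If $\mu<0$, every solution with $\varepsilon=\|U(0)-U_*\|_{H^1}$ sufficiently small is global, $\operatorname{dist}(U(t))\le C\varepsilon$, and $\operatorname{dist}(U(t))\to0$.*

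*iii) If $\mu>5/4$, there are solutions $U_j$ and times $t_j$ such that $U_j(0)-U_*$ is a Schwartz function which tends to $0$ in every $H^s$, while $\inf_j\operatorname{dist}(U_j(t_j))>0$.*

**Remark.** Thus $5/4$ is the exact threshold for stability in $H^1$. We do not treat $\mu=5/4$, and our exponent $\gamma$ is small. The perturbations in iii) are bounded in $L^1$ but not small there. We leave open whether they can be chosen small in $L^1$.

We apply the theorem to the complex Ginzburg-Landau equation

$$A_t=(1+i\alpha)A_{xx}+A-(1+i\beta)|A|^2A.$$

Here $\omega=\beta+(\alpha-\beta)k^2$. With $R=1-k^2$ and $G=2ik\xi-\alpha\xi^2$,

$$\lambda=-\xi^2-2i\alpha k\xi-R+(R^2+2\beta RG-G^2)^{1/2}.$$

One finds $d=1+\alpha\beta-2(1+\beta^2)k^2/R$, which vanishes at $k_*^2=(1+\alpha\beta)/(3+\alpha\beta+2\beta^2)$. At this point

$$b=\frac{2k_*(\alpha-\beta)}R,\qquad d'=-\frac{4(1+\beta^2)k_*}{R^2},\qquad a=\frac{J}{2(1+\beta^2)R},$$

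where $J=1+5\beta^2+\alpha^2(1-3\beta^2)+4\alpha\beta(\beta^2-1)$. Hypotheses (H1) and (H2) hold when $\alpha\neq\beta$ and $(\alpha,\beta)$ lies in the explicit sideband region of [vH], see [HRS, Section 3]. That region contains the sets $\{-1<\alpha\beta<\beta^2\}$ and $\{\beta=0\ne\alpha\}$.

**Corollary 1.2.** *For these parameters,*
$$\mu=\frac{6(1+\alpha\beta)(3+\alpha\beta+2\beta^2)}{J}>0.$$
*The wave with $k=k_*$ is stable under small bounded perturbations if $\mu<5/4$, and unstable if $\mu>5/4$. In particular, for $\beta=0$ the solution $\sqrt{2/3}\,e^{i(x/\sqrt3-\alpha t/3)}$ is unstable if $0<\alpha^2<67/5$, and stable if $\alpha^2>67/5$.*

For stability we must control solutions that may contain arbitrarily many interacting solitons. The $L^2$ norm of $u$, weighted by an exponential of the phase, decreases up to a term caused by solitons (Section 2). Their size is bounded by a maximum principle (Section 3), and the two estimates are combined in Section 4. Instability follows from a functional that increases near the solitons (Section 5).

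Several ingredients are borrowed. The mode filters and the modulated coordinates come from [S], [DSSS], [JZ]. The weighted energy is related to interaction functionals such as that of [T]. We use Miura's identity [M] and the removal of a bound state [DT], whose use for soliton stability goes back to [MV], see also [BuK].

## 2. The phase equation

We replace (1.1) by a scalar equation for the phase, together with one differential inequality for all the damped modes. Call a solution *regular* if, in the rest frame, $U-U_*$ is $C^1$ in $t$ with values in every $H^s$. We write $\|\cdot\|$ for the $L^2$ norm, and for a fixed $N\ge2$ we put

$$\bar h(x)=\sup_y\,(1+|x-y|)^{-N}|h(y)|.$$

**Proposition 2.1.** *Let $0<\delta_0\le1/100$ and $N\ge2$. To every regular solution starting sufficiently close to $U_*$ in $C^2$ one can associate, after a linear change of $(x,t)$, a phase $\phi$ and a function $Q\ge0$. Put $u=\phi_x$ and $M(t)=\|u\|_\infty+\|Q\|_\infty^{1/2}$. The solution, $\phi$ and $Q$ exist as long as $M$ stays below a fixed small constant, and they have the following properties.*

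*i) $\phi$ is $C^1$ in $t$ with values in $L^2$, and its Fourier transform is supported in a fixed bounded interval. $Q$ is $C^1$ in $t$ with values in every $W^{s,1}$.*

*ii) One has*
$$\phi_t=-u_{xx}+3u^2+\partial_x(-\Gamma u_{xx}+\mu u^2+r_1)+r_2,\tag{2.1}$$
$$|r_1|+|\partial_xr_1|\le C\bar u\,\overline{u_x},\qquad|r_2|\le C(\overline{u_x}^{\,2}+\bar u^3+\bar uQ^{1/2}+Q),\tag{2.2}$$
$$Q_t\le-cQ+C\bar u^4,\qquad|Q_x|\le CQ.\tag{2.3}$$
*Here $\Gamma-1$ is convolution with a Schwartz function of $L^1$ norm at most $\delta_0$.*

*iii) $c\|u\|_\infty-C(\|u\|_\infty^2+\|Q\|_\infty^{1/2})\le\operatorname{dist}(U)\le CM$.*

*iv) At $t=0$ one has $\|\phi\|_\infty+M\le C\|U-U_*\|_{C^2}$ and $\|\phi\|^2+\int Q\le C\|U-U_*\|_{H^2}^2$. Conversely, let $\phi_0$ be a real Schwartz function with small $L^2$ norm and Fourier support close to $0$. Then $(\phi,Q)=(\phi_0,0)$ corresponds to a Schwartz perturbation whose $H^s$ norms are $\mathcal O(\|\phi_0\|)$.*

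The proof is given in the Appendix.

A function $h$ with bounded Fourier support is reproduced by convolution with a Schwartz function. Hence $\overline{h_x}+\overline{\Gamma h}\le C\bar h$, and by Hölder's inequality

$$\bar h(x)^p\le C\int(1+|x-y|)^{-Np}|h(y)|^p\,dy,\qquad p\ge1.\tag{2.4}$$

We use the weights

$$W=\zeta\,e^{2\beta\phi},\qquad\zeta(x)=\ell^{-1}\big(1+(x-x_0)^2/\ell^2\big)^{-1},$$

where $\beta$ is now a free constant. We also allow $\ell=\infty$, meaning that $\zeta=1$ and that terms containing $\ell^{-1}$ are absent. We assume that $W$ is *tempered*:

$$W(x)\le C(1+|x-y|)^NW(y).$$

Then (2.4) gives $\int W\bar h^p\le C\int W|h|^p$ for $p\ge2$. Define

$$Z=\int W,\qquad E=\int W\big(\tfrac12u^2+\theta Q\big),\qquad\mathcal D=\int W(u_{xx}^2+u^4+Q+\ell^{-4}).$$

In this section, $o(1)$ refers to $M+\ell^{-1}\to0$.

**Lemma 2.2.** *If $\theta>0$ is small, and then $M+\ell^{-1}$ is small, the following hold.*

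*i) For any $\beta$, $\ \dot E\le-c\mathcal D+C\int W(u^4+\ell^{-4})$.*

*ii) If $\mu<0$, $\beta=-2\mu/3$ and $\ell=\infty$, then $\dot E\le-c\mathcal D$.*

*iii) Let $0\le\mu<5/4$ and $0<\beta\le1/3$. Suppose that a bounded function $V\ge0$ satisfies*
$$\int(u+V)h^2\ge-(1+o(1))\int h_x^2\qquad\text{for all }h\in H^1.\tag{2.5}$$
*Then $\dot E\le-c\mathcal D+C\int W(V^4+\ell^{-4})$.*

**Proof.** Give $\partial_x^ju$ and its barred version the degree $2+j$, and give $Q^{1/2}$ the degree $4$. Since $|W_x|\le C(|u|+\ell^{-1})W$, integration by parts yields

$$\int W|u_x|^{8/3}\le C\int W|u||u_x|^{2/3}\big(|u_{xx}|+(|u|+\ell^{-1})|u_x|\big).$$

By Young's inequality, $\int W|u_x|^{8/3}\le C\mathcal D$. Therefore a monomial in $\bar u,\overline{u_x},\overline{u_{xx}},Q^{1/2}$ has $W$-integral $\mathcal O(\mathcal D)$ if its degree is $8$, and $o(1)\mathcal D$ if its degree is larger.

Write Err for terms bounded by $(\delta+o(1))\mathcal D+C_\delta\ell^{-4}Z$ for every $\delta>0$. These include $\ell^{-1}$ times the $W$-integral of a monomial of degree at least $6$. By (2.1) and (2.2),

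$$|\phi_t|\le C(\overline{u_{xx}}+\bar u^2+Q^{1/2}).\tag{2.6}$$

Thus

$$\frac12\frac d{dt}\int Wu^2=-\int W(u_x+\beta u^2)\phi_t+\mathrm{Err}.$$

We insert (2.1) and integrate by parts. Up to Err, the terms $-u_{xx}$, $3u^2$, $\mu(u^2)_x$ and $-\partial_x\Gamma u_{xx}$ contribute, respectively,

$$-3\beta\int Wuu_x^2,\qquad-\beta\int Wu^4,\qquad-2\mu\int Wuu_x^2,\qquad-\int Wu_{xx}\Gamma u_{xx}.$$

The remainders contribute Err. By Schur's test, $\Gamma-1$ has norm at most $\delta_0+o(1)$ on $L^2(W)$. Hence

$$\frac12\frac d{dt}\int Wu^2\le-\int W\Big(\tfrac{49}{50}u_{xx}^2+(2\mu+3\beta)uu_x^2+\beta u^4\Big)+\mathrm{Err}.\tag{2.7}$$

Moreover, (2.3) gives $\frac d{dt}\int WQ\le-c\int WQ+C\int Wu^4+\mathrm{Err}$. This proves ii). It also proves i), since $\int Wuu_x^2=-\frac12\int Wu^2u_{xx}+\mathrm{Err}$.

For iii), let $u_-=\max(-u,0)$ and $h_0=(u_x^2+\frac49u_-^3)^{1/2}$. Then $|\partial_xh_0|\le|u_{xx}-\frac23u_-^2|$. We apply (2.5) to $h=W^{1/2}h_0$ and use $\int Wu_-^2u_{xx}=2\int Wu_-u_x^2+\mathrm{Err}$. The terms in $u_-^4$ cancel, and we obtain

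$$\int W\big(u_{xx}^2+uu_x^2-\tfrac83u_-u_x^2\big)\ge-\int WVh_0^2+\mathrm{Err}.$$

The left side is at most $\int W(u_{xx}^2+\frac{11}3uu_x^2)$, and $\int WVh_0^2\le\delta\mathcal D+C_\delta\int WV^4$. Finally $0<2\mu+3\beta\le\frac{21}{22}\cdot\frac{11}3$ and $\frac{21}{22}<\frac{49}{50}$. So (2.7) gives iii). ∎

## 3. A maximum principle

We now establish (2.5) for $0\le\mu<5/4$, with a small $V$. We start the clock at a large time $T_0$, and $o(1)$ refers to $T_0\to\infty$. For $0<\eta\le1/10$, put

$$V_0=e^{-2\phi/3},\qquad V=V_0(1+tV_0^2)^{-\eta}.$$

Then

$$V_x=-sVu,\qquad V_t\ge-sV\phi_t-\eta V^3,\tag{3.1}$$

where $s=s(\phi,t)$ has bounded $\phi$-derivatives and $|s-\frac23|\le2\eta$. Consider the Riccati equation with a cubic correction

$$m_x+m^2+\nu m^3=P,\qquad P=u+V-KQ,\qquad\nu=\tfrac52-\tfrac23\mu.\tag{3.2}$$

We assume that, for some $0<\gamma\le1$ and all $t\in[T_0,T]$,

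$$M(t)\le t^{-\gamma},\qquad|\phi|\le6\log t.\tag{3.3}$$

This implies $V\ge t^{-5}$.

**Proposition 3.1.** *There are $\eta,\delta_0>0$, depending only on $\mu$, with the following property. Let $N\ge20/\gamma$, let $K$ be large, and then let $T_0$ be large. Assume that (3.3) and $V\le t^{-\gamma}$ hold on $[T_0,T]$, and that $P(\cdot,T_0)>0$. Then for each $t\in[T_0,T]$, Eq. (3.2) has a solution on $\mathbb R$ with $|m|\le2t^{-\gamma/2}$. In particular, (2.5) holds.*

Call $m$ *admissible* if it solves (3.2) on $\mathbb R$ and $|m|\le1/10$. Such an $m$ satisfies $m^2\le\frac43\|P\|_\infty\le4t^{-\gamma}$, since otherwise it would leave the strip $|m|\le 1/10$ in one direction. The proposition rests on the following inequality at a fixed time.

**Lemma 3.2.** *Let $m$ be admissible, and let $\rho>0$ solve $\rho_x=(2m+3\nu m^2)\rho$. If $\rho$ decays exponentially at both ends, then $\int\rho P_t>0$.*

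**Proof.** Normalize $\int\rho=1$ and write $\langle G\rangle=\int\rho G$. Put

$$n=m_x,\qquad\sigma=V-m^2,\qquad u_0=n-\sigma,\qquad\mathcal S=n_x^2+|n|^3+m^6+V^3.$$

Then $u=u_0+\nu m^3+KQ$. Give $m,n,n_x,V$ the degrees $1,2,3,2$. All these functions are uniformly $o(1)$. We write $G_1\simeq G_2$ if $|\langle G_1-G_2\rangle|\le o(1)\langle\mathcal S+Q\rangle$.

*Negligible terms.* Over distances $t^{\gamma/2}$, the function $\rho$ changes by at most an absolute factor. Larger distances contribute $\mathcal O(t^{-19})$ to (2.4) when $p\ge2$, whereas $\mathcal S\ge t^{-15}$. Hence

$$\langle\bar u^3+\overline{u_x}^{\,2}\rangle\le C\langle\mathcal S\rangle+o(1)\langle Q\rangle,$$

with $C$ independent of $K$. Consequently every monomial of degree at least $7$ in $m,n,n_x,V,\bar u,\overline{u_x}$ is $\simeq0$. The same is true of $Q$ or $Q_x$ times a monomial of positive degree.

By (3.1), $V_x$ has degree $4$. If $\Xi(m,n,V)$ is continuous, piecewise polynomial and of degree $5$, integration by parts therefore gives

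$$\Xi_nn_x+\Xi_mn+2m\Xi\simeq0.\tag{3.4}$$

In particular,

$$\begin{gathered}mnn_x\simeq-\tfrac12n^3-m^2n^2,\qquad m^3n_x\simeq-3m^2n^2-2m^4n,\\5m^4n\simeq-2m^6,\qquad3Vm^2n\simeq-2Vm^4,\qquad V^2n\simeq-2V^2m^2.\end{gathered}\tag{3.5}$$

We evaluate $\langle P_t\rangle$ term by term. Below, $C_0$ denotes constants that depend only on $\mu$.

*The KdV terms.* With $Y=-m_{xxx}-6\sigma n$, Miura's identity reads

$$-\partial_x^3u_0+6u_0\partial_xu_0=(\partial_x+2m)Y+V_{xxx}+6\sigma V_x.$$

Also $\langle(\partial_x+2m)Y\rangle=-3\nu\langle m^2Y\rangle$. The terms containing $Q$ are negligible once the derivatives are moved onto $\rho$. The terms linear in $\nu$ are $\nu$ times

$$\begin{aligned}-3m^2Y-(m^3)_{xxx}+6(u_0m^3)_x&\simeq18m^2\sigma n-18mnn_x-6n^3-12m^4(n-\sigma)\\&\simeq3n^3+18m^2n^2.\end{aligned}$$

Thus

$$-u_{xxx}+6uu_x\simeq\nu(3n^3+18m^2n^2)+V_{xxx}+6\sigma V_x.\tag{3.6}$$

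*The derivatives of $V$.* We have $V_{xxx}\simeq-sVu_{xx}$ and $sV\phi_t\simeq sV(-u_{xx}+3u^2)$. For the second relation, move the derivatives in $\partial_x^2\Gamma u_x$ and $\partial_x(\mu u^2+r_1)$ onto $\rho sV$. The terms in $u_{xx}$ cancel, and $3u^2+6\sigma u$ equals $3(n^2-\sigma^2)$ to leading degree. So (3.1) gives

$$\langle V_{xxx}+6\sigma V_x+V_t\rangle\ge\langle2V(\sigma^2-n^2)\rangle-C_0\eta\langle\mathcal S\rangle-o(1)\langle\mathcal S+Q\rangle.\tag{3.7}$$

*The dissipative terms.* These contribute $\int(\rho_{xxx}\Gamma u_x+\mu\rho_{xx}u^2)$. Replacing $\Gamma$ by $1$ costs at most $C_0\delta_0\langle\mathcal S\rangle+o(1)\langle\mathcal S+Q\rangle$, by the same splitting of distances as above. Using (3.5), what remains is the average of

$$\begin{aligned}&(2n_x+12mn+8m^3)(n_x+2mn)+\mu(2n+4m^2)(n-\sigma)^2\\&\qquad\simeq2n_x^2-8n^3-16m^2n^2+\mu(2n^3+8m^2n^2-4Vn^2).\end{aligned}\tag{3.8}$$

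*The remainders.* In $\int(\rho_{xx}r_1-\rho_xr_2)$, the only term that is not negligible is $C\langle|m|\bar uQ^{1/2}\rangle$. It is at most $\delta_0\langle\mathcal S\rangle+C\langle Q\rangle$, with $C$ independent of $K$. On the other hand, $-KQ_t\ge cKQ-CK\bar u^4$, and $K\bar u^4\simeq0$. For large $K$, this absorbs all errors involving $Q$.

Adding these contributions and inserting the value of $\nu$, we find

$$\langle P_t\rangle\ge\big\langle\mathcal A+(5-4\mu)(m^2+V)n^2\big\rangle-\big(C_0(\eta+\delta_0)+o(1)\big)\langle\mathcal S\rangle+\langle Q\rangle,\tag{3.9}$$

where

$$\mathcal A=2n_x^2-\tfrac12n^3+24m^2n^2-7Vn^2+2V\sigma^2.$$

*Positivity.* In (3.4), choose

$$\Xi=\tfrac32m\sigma^2+\begin{cases}4m\sigma n-2mn^2,&n\le0,\\6mn^2,&n\ge0.\end{cases}$$

Adding the left side of (3.4) to $\mathcal A$ gives $2(n_x+\frac14\Xi_n)^2+\mathcal R$, where

$$\mathcal R=(n+\sigma)^2\big(2V+m^2-\tfrac52n\big)\qquad\text{for }n\le0,$$

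$$\mathcal R=\tfrac{11}2n^3+(18m^2-7V)n^2+\tfrac32\sigma(V-5m^2)n+(2V+3m^2)\sigma^2\qquad\text{for }n\ge0.$$

The first expression is non-negative. If $\sigma\le0$, so is every term of the second. If $\sigma\ge0$, the second equals

$$\big(\tfrac{11}2n^3-7\sigma n^2+2\sigma^3\big)+\tfrac32\sigma^2n+m^2(11n^2-6\sigma n+5\sigma^2).$$

The first bracket is at least $(3(121/8)^{1/3}-7)\sigma n^2\ge0$, by the inequality of the means. The last bracket is a positive definite form.

Since $\mu<5/4$, the function $\mathcal R+(5-4\mu)(m^2+V)n^2$ is non-negative for $V\ge0$, and it vanishes only where $n=\sigma=0$. On that set, $V^2(n+2m^2)$ is positive except at the origin, and this expression is $\simeq0$ by (3.5). We add a small multiple of it. By homogeneity and compactness, applied separately to $n\le0$ and $n\ge0$, the sum is at least $c_0(|n|^3+m^6+V^3)$. Together with the square, this controls $n_x^2$ as well.

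Hence the first term of (3.9) is at least $c_0\langle\mathcal S\rangle-o(1)\langle\mathcal S+Q\rangle$, with $c_0>0$ depending only on $\mu$. We choose $\eta$ and $\delta_0$ small compared with $c_0$. ∎

**Proof of Proposition 3.1.** Suppose that $\underline m$ takes values in the strip and satisfies $\underline m_x+\underline m^2+\nu\underline m^3\le P$. Then the region between $\underline m$ and $1/10$ is invariant for increasing $x$, so it contains an admissible solution. At $t=T_0$ we can take $\underline m=0$.

The set of times with an admissible solution is closed. It therefore suffices to pass from a time $t_1$ in this set to slightly later times. Let $m$ be admissible at $t_1$. As $|x|\to\infty$, $P$ tends to a positive constant. Hence $m$ tends at each end to one of the two small equilibria, and $2m+3\nu m^2$ has non-zero limits. We claim that

$$z_x+(2m+3\nu m^2)z=P_t-c_1$$

has a bounded solution for some $c_1>0$.

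If the limit at $-\infty$ is positive and the limit at $+\infty$ is negative, take $c_1=\langle P_t\rangle$. This is positive by Lemma 3.2, and $z=\rho^{-1}\int_{-\infty}^x\rho(P_t-c_1)$ is bounded. In the other three cases there is a bounded solution for every bounded right side, and we take $c_1=1$.

Now $\underline m=m+(t-t_1)z$ is a subsolution for small $t-t_1>0$. This proves existence. Finally,

$$\int(u+V)h^2\ge\int Ph^2=\int\big(-2mhh_x+(1+\nu m)m^2h^2\big)\ge-(1+o(1))\int h_x^2.\qquad∎$$

## 4. The stable case

**Proof of Theorem 1.1 i).** It suffices to treat perturbations with compact support, with constants independent of the support. Indeed, the solutions with truncated data converge locally uniformly, and the bound on dist passes to the limit.

After one unit of time the solution is regular and $\mathcal O(\varepsilon)$-close to $U_*$ in $C^2$. We relabel this time as $T_0=1/\varepsilon$. Then $\|\phi\|_\infty+M\le C/T_0$ and $P>0$ at $T_0$.

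Take $\eta$ and $\delta_0$ from Proposition 3.1, and set $\gamma=\eta/8$ and $N=2+36/(\eta\gamma)$. We assume (3.3) on $[T_0,T]$ and show that it holds strictly at $T$, uniformly in $x$. This proves the theorem, by Proposition 2.1 iii).

From (3.3) we get

$$|\phi(x)-\phi(y)|\le1+\frac{12}\gamma\log(1+|x-y|),$$

by distinguishing whether or not $|x-y|\le t^\gamma$. So $W$ is tempered whenever $|\beta|\le3/(2\eta)$. In the following steps, $x_0$ is arbitrary.

*Step 1: a lower bound on the phase.* Take $\beta=-3/(2\eta)$ and $\ell=T$. By (2.1), $\phi_t-3u^2=\partial_xF+r_2$ with $|F|\le C(\overline{u_x}+\bar u^2)$. Integration by parts gives $\int Wu_x^2\le\delta\int Wu^2+C_\delta\mathcal D$. Another integration by parts and (2.2) then give

$$\Big|\int W(\phi_t-3u^2)\Big|\le\int Wu^2+C\mathcal D+C\ell^{-2}Z.$$

Hence $\dot Z\le-4|\beta|\int Wu^2+C\mathcal D+CT^{-2}Z$. We add a large multiple $C_1$ of Lemma 2.2 i) and use $u^4=o(1)u^2$. This yields

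$$\frac d{dt}(Z+C_1E)\le CT^{-2}Z,$$

so $Z(T)\le C$. Since $|\phi_x|\le1$, it follows that $e^{-3\phi(x_0,T)/\eta}\le CT\le T^2$.

This is stronger than the lower bound in (3.3). The argument applies with any $t\le T$ in place of $T$, and it gives

$$V\le V_0^{1-2\eta}t^{-\eta}\le t^{-\eta/2}.$$

Therefore Proposition 3.1 and Lemma 2.2 iii) apply on $[T_0,T]$.

*Step 2: an upper bound on the phase.* Take $\beta=1/3$ and $\ell=T$. Then $WV^4\le\zeta$, and (2.6) gives $|\dot Z|\le C(Z\mathcal D)^{1/2}$. Hence

$$\frac d{dt}(E+Z/T)\le C+CT^{-2}Z.$$

Thus $Z(T)\le CT^2$ and $e^{2\phi(x_0,T)/3}\le CT^3$. It follows that $\phi(x_0,T)\le5\log T$.

*Step 3: decay.* Take $\beta=\eta/192$ and $\ell=T^{\eta/2}$. Then $T^{-\eta/16}\le e^{2\beta\phi}\le T^{\eta/16}$. By the Schwarz inequality, $E^2\le CZ\mathcal D$. On $[\max(T_0,T/2),T]$ we therefore have

$$\dot E\le-cT^{-\eta/16}E^2+CT^{\eta/16-2\eta}.$$

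It follows that $E(T)\le CT^{\eta/16-\eta}$. When $T<2T_0$, we use here that $E(T_0)\le CT_0^{-2}$. By (2.4) and the bound $|Q_x|\le CQ$,

$$u(x_0,T)^2+Q(x_0,T)\le C\ell\,T^{\eta/16}E(T)\le CT^{-3\eta/8}.$$

Thus $M(T)\le CT^{-3\eta/16}<T^{-\gamma}$. ∎

**Proof of Theorem 1.1 ii).** Again we start after one unit of time. Take $N=2$, $\beta=-2\mu/3$, $\ell=\infty$, and put $z=\max(-\phi-1,0)$. Suppose that $\phi\ge-2$ and $E+\int z^5\le\varepsilon$ on some time interval.

Then $W\ge c$ and $M^2\le CE$. Also $\partial_xW^{1/2}$ is bounded in $L^2$, so $W$ is tempered. Lemma 2.2 ii) gives

$$E(t)+c\int_0^t\mathcal D\le C\varepsilon^2.$$

Let $F=-\Gamma u_{xx}+\mu u^2+r_1$. We have $\int(F^2+|r_2|^{4/3})\le C\mathcal D$, and hence

$$\begin{aligned}\frac15\frac d{dt}\int z^5&=\int\big(-3z^4u^2+6z^2u^3-4z^3uF-z^4r_2\big)\\&\le-2\int z^4u^2+\int z^{16}+C\mathcal D.\end{aligned}$$

Integrating $\partial_xz^{11/2}$ gives $\|z\|_\infty^{11}\le C\int z^5\int z^4u^2$. Thus $\int z^{16}\le C\varepsilon^2\int z^4u^2$, and we conclude that $\int z^5\le C\varepsilon^2$. As $|z_x|\le1$, this implies $\|z\|_\infty\le C\varepsilon^{1/3}$.

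All our assumptions are thereby improved, so they hold for all time, and $M\le C\varepsilon$. Finally, $u$ is uniformly Lipschitz in $(x,t)$ and $\iint u^4<\infty$. Hence $\|u\|_\infty\to0$, and then $\|Q\|_\infty\to0$ by (2.3). ∎

## 5. The unstable case

Let $\mu>5/4$, and take $N=2$ and $W=1$. We write

$$u_t=-u_{xxx}+6uu_x+R,\qquad R_0=-u_{xxxx}+\mu(u^2)_{xx}.$$

Suppose that $-\partial_x^2+u$ has lowest eigenvalue $-\kappa^2<0$, with normalized ground state $g>0$. In this section we put

$$\rho=g^2,\qquad m=g_x/g,\qquad e=u-2m_x,\qquad\Phi=\int_{-\infty}^x\rho,\qquad I=\int\Phi e^2.$$

Then $u=m_x+m^2-\kappa^2$, and $e$ is the potential with its ground state removed. We have $u^2-e^2=\partial_x(\frac43m^3-4\kappa^2m)$ and $m(\pm\infty)=\mp\kappa$. Therefore

$$\|e\|^2=\|u\|^2-\tfrac{16}3\kappa^3,\qquad I=\int\Phi u^2+\tfrac43\int\rho m^3-\tfrac83\kappa^3.\tag{5.1}$$

**Lemma 5.1.** *Along the KdV vector field, $\kappa$ and $\|e\|$ are constant, and*
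$$\dot I=-\int\rho\Big(3\big(e_x+\tfrac43me\big)^2+\big(2\kappa^2+\tfrac23m^2\big)e^2\Big).$$

**Proof.** By the Lax equations, $\kappa$ is constant and $g_t=(2u-4\kappa^2)g_x-u_xg$. This means that $\Phi_t=(2e-4\kappa^2)\rho$. By Miura's identity $e$ also solves the KdV equation, so

$$(e^2)_t=\partial_x\big(-(e^2)_{xx}+3e_x^2+4e^3\big).$$

Since $\rho_{xx}=(6m^2-2\kappa^2-2e)\rho$, we get

$$\dot I=-\int\rho\big(3e_x^2+4e^3+6(\kappa^2-m^2)e^2\big).$$

Now use $\int2\rho mee_x=\int\rho(\kappa^2-3m^2+e)e^2$. ∎

Define

$$w=u+4\kappa\rho,\qquad d_0=\kappa^7+\|u_{xx}\|^2,\qquad j=\kappa^3\int\rho e^2,\qquad\gamma_0=\tfrac{128}{35}\big(\mu-\tfrac54\big).$$

Then $\frac d{dt}\kappa^3=-\frac32\kappa\int\rho R$, and by (5.1), $\frac d{dt}\|e\|^2=2\int wR$.

**Lemma 5.2.** *There is $\alpha_0>0$ such that the following hold when $\|e\|^2\le\alpha_0^2\kappa^3$. The constants depend only on $\mu$ and, where indicated, on $\delta$.*

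*i) $\|w\|\le C\|e\|$ and $d_0\le C(\kappa^7+\|w_{xx}\|^2)$. If $h$ is $\kappa\rho$, $w$, or the $L^2$ gradient $\nabla I$, then $\|h\|^2\le C\kappa^3$ and $\|h_{xx}\|^2\le Cd_0$.*

*ii) For every $\delta>0$,*
$$-\tfrac32\kappa\int\rho R_0\ge\gamma_0\kappa^7-\delta d_0-C_\delta j,$$
$$2\int wR_0\le-\|w_{xx}\|^2+C\|w\|^{14/3}+\delta d_0+C_\delta j.$$

**Proof.** By scaling and translation, we may assume $\kappa=1$ and $m(0)=0$. Then $z=m+\tanh x$ solves

$$z_x=-2z\tanh x+z^2-e,\qquad z(0)=0.$$

The linear part is damping in both directions away from $0$, so a continuity argument gives $\|z\|_{H^1}\le C\|e\|$. Thus $u$ is $\mathcal O(\|e\|)$-close in $L^2$ to $-2\operatorname{sech}^2x$, and

$$\rho=\tfrac12\operatorname{sech}^2x\;\exp\big(\mathcal O(\|e\|)(1+|x|^{1/2})\big).$$

It follows that $\|w\|\le C\|e\|$, that $g$ and $\rho$ are bounded in $H^2$, and that the eigenvalue $-1$ is uniformly isolated.

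A variation $\dot u$ therefore produces variations with $|\dot\kappa|+\|\dot g\|\le C\|\dot u\|_{H^{-2}}$. The variation of $\int\rho m^3$ is $-\int g\dot g(6mm_x+4m^3)$, and $\|\dot\Phi\|_\infty\le2\|\dot g\|$. By (5.1), $\nabla I-2\Phi u$ is bounded in $H^2$. This proves i).

For ii), write

$$\int wR_0=-\|w_{xx}\|^2+\mu\int w_{xx}w^2+X_1,\qquad X_1=\int w_{xx}(4\rho_{xx}-8\mu\rho w+16\mu\rho^2),$$

and put $X_2=\int\rho R_0=\int\rho_{xx}(\mu u^2-u_{xx})$. The term $\mu\int w_{xx}w^2$ is handled by $\|w\|_4^4\le C\|w\|^{7/2}\|w_{xx}\|^{1/2}$. At the soliton,

$$X_1=0,\qquad X_2=\frac{320-256\mu}{105}=-\tfrac23\gamma_0.$$

It remains to show that $X_1$ and $X_2$ differ from these values by at most $\delta d_0+C_\delta j$.

Suppose not. Then there is a sequence whose $i$-th member has a difference larger than $\delta d_0+ij$. As $|X_1|+|X_2|\le Cd_0^{1/2}$, the sequence is bounded in $H^2$, and $j\to0$. Hence $e\to0$ in $L^2_{\rm loc}$ and $z\to0$ locally uniformly. So $u$ tends to the soliton weakly in $H^2$ and locally uniformly. By the uniform decay of $\rho$, we also have $\rho\to\frac12\operatorname{sech}^2x$ in $H^2$. Therefore $X_1$ and $X_2$ converge to their soliton values, a contradiction. ∎

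**Proof of Theorem 1.1 iii).** Consider a solution with $Q(0)=0$, for as long as $\|u\|_\infty\le\epsilon_1$. By (2.3), $Q\le C\epsilon_1^4$, so Proposition 2.1 applies. Also $\kappa^2\le\epsilon_1$. Here $o(1)$ refers to $\epsilon_1\to0$.

For $0<\alpha\le\min(\alpha_0,1)$, define

$$H=\alpha^2\kappa^3-\|e\|^2-C_\delta\kappa I-\theta\int Q.$$

Suppose that $H>0$, so that Lemma 5.2 applies. Then $\int u^4\le Cd_0$, and $d_0\le C\kappa^3$ because $u$ has bounded Fourier support. For $h$ as in Lemma 5.2 i),

$$\|h_x\|_4\le C\|h\|^{3/8}\|h_{xx}\|^{5/8}=o(1)\,d_0^{1/4}.$$

The power counting of Section 2 gives $\|r_1\|^2=o(1)\mathcal D$ and $\|r_2\|_{4/3}\le C\mathcal D^{3/4}$. Hence

$$\Big|\int h(R-R_0)\Big|\le C_0\delta_0d_0+o(1)\Big(d_0+\int Q\Big),$$

where $C_0$ depends only on $\mu$. Also $|\int hR_0|\le C_0d_0$.

Lemma 5.1 now gives $\frac d{dt}(\kappa I)\le-2j+o(1)(d_0+\int Q)$, and (2.3) gives $\frac d{dt}\int Q\le-c\int Q+Cd_0$. Adding these to Lemma 5.2 ii), the terms in $j$ have a favorable sum, and

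$$\begin{aligned}\dot H\ge{}&(\gamma_0\alpha^2-C_0\alpha^{14/3})\kappa^7+\|w_{xx}\|^2+c\theta\int Q\\&-(2\delta+C_0\delta_0+C\theta)d_0-o(1)\Big(d_0+\int Q\Big).\end{aligned}$$

We choose first $\alpha$, then $\delta$ and $\delta_0$, then $\theta$, and finally $\epsilon_1$ small. Since $d_0\le C_0(\kappa^7+\|w_{xx}\|^2)$, we obtain

$$\dot H\ge\tfrac12\gamma_0\alpha^2\kappa^7\ge cH^{7/3}.$$

So if $H(0)>0$, then $H$ stays positive and would blow up in finite time. But $H\le\kappa^3\le\epsilon_1^{3/2}$. Hence $\|u\|_\infty$ reaches $\epsilon_1$ in finite time. At that time Proposition 2.1 iii) gives

$$\operatorname{dist}(U)\ge c\epsilon_1-C\epsilon_1^2\ge\tfrac12c\epsilon_1.$$

It remains to choose the data. Take a real $F$ with $\hat F\in C_c^\infty$ such that $F'$ is close to $-2\operatorname{sech}^2x$ in $L^2$. By (5.1) and continuity, we can arrange that $\|e\|^2\le\frac12\alpha^2\kappa^3$ for $u=F'$. This inequality is scale invariant, so it also holds for $\phi_0=\tau F(\tau x)$.

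Since $I\le\|e\|^2$, we have $H(0)>0$ for small $\tau$. Moreover $\|\phi_0\|=\mathcal O(\tau^{1/2})$. We let $\tau\to0$ and use Proposition 2.1 iv). ∎

## Appendix. Derivation of the phase equation

We prove Proposition 2.1. Normalize $k_*=1$ and work in the rest frame, so that $\omega(1)=0$ and $U_t=\mathsf DU_{xx}+c_*U_x+f(U)$. Put $\lambda(\xi)=\lambda(\xi,1)$.

**Mode filters.** Let $p(\xi)$ and $p^*(\xi)$ be the critical eigenfunctions of $L_\xi$ and of its adjoint. We choose them smooth in $\xi$, with $p(0)=U_*'$, $p(-\xi)=\overline{p(\xi)}$ and $\langle p^*,p\rangle=1$. For small $\xi_0$, let $0\le\chi\le1$ be an even smooth cutoff, supported in $[-\xi_0,\xi_0]$ and equal to $1$ on $[-\xi_0/2,\xi_0/2]$.

Let $X$ be the space of real $L^2$ functions with Fourier support in $[-\xi_0,\xi_0]$. With $\check G$ the Bloch transform of $G$, define

$$S\psi=\int e^{i\xi y}p(\xi,y)\hat\psi(\xi)\,d\xi\quad(\psi\in X),\qquad\widehat{\Pi G}=\chi\,\langle p^*,\check G\rangle,\qquad\Lambda=\lambda(-i\partial_y).$$

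Let $\Pi_1$ be defined like $\Pi$, with $\chi(2\xi)$ in place of $\chi$. Then

$$LS=S\Lambda,\qquad\Pi L=\Lambda\Pi,\qquad\Pi S=\chi(-i\partial_y),\qquad S\psi=\psi U_*'+S_1\psi_y.$$

The operators $S$, $S_1$, $\Pi$, $\Pi_1$ and $\psi_y\mapsto\Lambda\psi$ have smooth kernels which, with all their derivatives, decay faster than any power away from the diagonal. Enlarging the cutoff in $\Pi$ gives a left inverse of $S$ of the same kind.

**The decomposition.** Write $U(y+\psi(y,t),t)=U_*(y)+w(y,t)$, and put $q=\psi_y$ and $J=(1+q)^{-1}$. The function $\tilde U=U_*+w$ satisfies

$$\tilde U_t=(\psi_t+c_*)J\tilde U_y+\mathsf DJ(J\tilde U_y)_y+f(\tilde U).$$

Separating the linear terms gives

$$(\partial_t-L)(w-\psi U_*')=\mathcal N=\mathcal N_0+\psi_tB,\qquad B=J(w_y-qU_*').\tag{A.1}$$

Here $\mathcal N_0$ is a smooth function of $(y,q,q_y,w,w_y,w_{yy})$, periodic in $y$, with no constant or linear part. It is affine in $(w_y,w_{yy})$, with coefficients that depend only on $(q,q_y)$.

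Given $U$, we define $\psi$ by

$$\psi_t=\Lambda\psi-\Pi\mathcal N.\tag{A.2}$$

As long as $B$ is small in $L^2$ of each unit interval, this can be solved for $\psi_t$, and it is a locally Lipschitz differential equation in $X$. Then $v=w+S_1q$ satisfies $v_t=Lv+(1-S\Pi)\mathcal N$.

As initial value we take the small fixed point of

$$\psi\mapsto-\Pi\big[U(\cdot+\psi,0)-U_*-\psi U_*'\big],$$

which is a contraction in both $L^2$ and $L^\infty$. This choice gives $\Pi_1v(0)=0$. Since $\Pi_1(1-S\Pi)=0$, we have $\Pi_1v=0$ for all $t$. Therefore

$$v_t=L_1v+(1-S\Pi)\mathcal N,\qquad L_1=L-S\Pi_1.$$

By (H1), the sectorial operator $L_1$ generates an exponentially decaying semi-group.

**The function $Q$.** For large $C_1$, the quadratic form

$$\mathcal Q(h)=\|h\|_{H^1}^2+C_1\int_0^\infty\|e^{tL_1}h\|^2dt$$

is equivalent to $\|h\|_{H^1}^2$. If $h_t=L_1h+G$, then $\frac d{dt}\mathcal Q(h)\le-c\|h\|_{H^2}^2+C\|G\|^2$. For small $\delta$, we set

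$$Q(y_0,t)=\mathcal Q(\varpi v),\qquad\varpi(y)=\big(1+\delta^2(y-y_0)^2\big)^{-N-1}.$$

Then $|Q_{y_0}|\le C\delta Q$ and $\|[\varpi,L_1]v\|\le C\delta\|\varpi v\|_{H^1}$, with $C$ independent of $\delta$.

Write $\mathcal N=\mathcal N_1-B\,\Pi\mathcal N$, where $\mathcal N_1=\mathcal N_0+B\Lambda\psi$. We have

$$|\mathcal N_1|\le C\bar q^2+CM(|v|+|v_y|+|v_{yy}|).$$

The operator $B\Pi$ has norm $\mathcal O(M)$ on polynomially weighted $L^2$ spaces. Hence

$$\|\varpi(1-S\Pi)\mathcal N\|\le C\bar q(y_0)^2+CM\|\varpi v\|_{H^2}.$$

Thus $Q_t\le-cQ+C\bar q^4$, with $c$ independent of $\delta$. For small $\delta$, the same inequality holds in the frame moving with velocity $\omega'$. This is (2.3).

While $M$ is small, $U$ is bounded and $B$ is small, so the solution and the decomposition can be continued. Part iv) follows from the choice of $\psi(0)$; for the converse statement, take $v(0)=0$.

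**The remainders.** Let $\mathcal N_2$ be the part of $\mathcal N_1$ that is quadratic in $q$ when $v=0$. Near any point $y$, the $H^1$ norm of $v$ is at most $C(1+|y-y_0|)^{2N+2}Q(y_0)^{1/2}$. Moving one derivative from $v_{yy}$ onto the kernel of $\Pi$, we get

$$|\Pi(\mathcal N_1-\mathcal N_2)|\le C(\bar q^3+\bar qQ^{1/2}+Q).\tag{A.3}$$

Thus $|\Pi\mathcal N_1|\le C(\bar q^2+Q)$. A Neumann series in a polynomially weighted supremum norm gives the same bound for $\Pi\mathcal N$. Consequently $\Pi(B\,\Pi\mathcal N)$ also obeys the bound in (A.3).

Because $3\xi_0<1$, the map $q\mapsto-\Pi\mathcal N_2$ is a bilinear Fourier multiplier. Its symbol is smooth and symmetric, and we expand it as

$$\Sigma(\xi_1,\xi_2)=\Sigma_0+i\Sigma_1(\xi_1+\xi_2)+\sum_{j,l}\xi_j\xi_l\Sigma_{jl}(\xi_1,\xi_2).$$

We may take the $\Sigma_{jl}$ smooth with compact support. Using $\xi_j^2=\xi_j(\xi_1+\xi_2)-\xi_1\xi_2$, the last sum contributes a term $\partial_yr_1$ with $|r_1|+|\partial_yr_1|\le C\bar q\,\overline{q_y}$, and a term bounded by $C\overline{q_y}^{\,2}$.

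Finally, on $X$ we have $\Lambda=-\omega'\partial_y-b\partial_y^3-a\Gamma\partial_y^4$, where the symbol of $\Gamma-1$ is smooth and vanishes at $0$. After multiplication of this symbol by $\chi(\xi/2)$, its kernel has $L^1$ norm $\mathcal O(\xi_0)$. We fix $\xi_0$ so that this is at most $\delta_0$.

**The coefficients.** The wave train with $k=(1+z)^{-1}$ gives a solution of (A.1) with $\psi=zy+t\,\omega(k)/k$ and $w$ periodic. Differentiating at $z=0$ gives $L(\partial_zw+S_11)=0$. So, for a suitable translate, $w=-zS_11+\mathcal O(z^2)$.

We linearize (A.1) at this solution in the direction of its critical Bloch wave. As variation of $\psi$ we take $e^{\lambda^zt+i\xi y}$, where

$$\lambda^z=\lambda(k\xi,k)+i\xi\omega(k).$$

We normalize the Bloch wave so that its profile is $-p(\xi)$ at $z=0$. The variation of $v$ is then $\mathcal O(z)$. Pairing with $p^*(\xi)$, we find for small $\xi$

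$$\lambda^z-\lambda(\xi)=2iz\xi\,\Sigma(0,\xi)+\mathcal O(z^2).$$

On the other hand, $\partial_z\lambda^z=i\omega''\xi+d'\xi^2+\mathcal O(\xi^3)$ at $z=0$. Hence $\Sigma_0=\omega''/2$ and $\Sigma_1=-d'/2$.

Now take $(b/a)(y-\omega't)$ and $b^4t/a^3$ as new space and time variables, and set $\phi=a\omega''\psi/(6b^2)$. Then (A.2) becomes (2.1), with the bounds (2.2).

**The distance.** The upper bound in iii) follows from $|w|+|q|\le CM$. For the lower bound, let $\Delta h=h(\cdot+2\pi)-h$. At $x=y+\psi(y)$, Taylor's formula gives

$$\Delta U(x)=-(S\Delta\psi)(y)+\mathcal O(\|q\|_\infty^2+\|v\|_\infty).$$

The operator $S$ has a left inverse that is bounded on $L^\infty$, and the symbol $(e^{2\pi i\xi}-1)/\xi$ does not vanish on $[-\xi_0,\xi_0]$. Therefore $\|S\Delta\psi\|_\infty\ge c\|q\|_\infty$. Since $\|\Delta U\|_\infty\le2\operatorname{dist}(U)$, this proves iii). ∎

## References

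[B] Bukieda, E.: Nonlinear diffusive stability at the Eckhaus boundary in the case of short-wave destabilization. arXiv:2612.07647 (2026).

[BK] Bricmont, J., and A. Kupiainen: Renormalization group and the Ginzburg-Landau equation. Comm. Math. Phys. **150**, 193–208 (1992).

[BuK] Buckmaster, T., and H. Koch: The Korteweg-de Vries equation at $H^{-1}$ regularity. Ann. Inst. H. Poincaré Anal. Non Linéaire **32**, 1071–1098 (2015).

[CEE] Collet, P., J.-P. Eckmann, and H. Epstein: Diffusive repair for the Ginzburg-Landau equation. Helv. Phys. Acta **65**, 56–92 (1992).

[DSSS] Doelman, A., B. Sandstede, A. Scheel, and G. Schneider: The dynamics of modulated wave trains. Mem. Amer. Math. Soc. **199**, no. 934 (2009).

[DT] Deift, P., and E. Trubowitz: Inverse scattering on the line. Comm. Pure Appl. Math. **32**, 121–251 (1979).

[EW] Eckmann, J.-P., and C.E. Wayne: Non-linear stability analysis of higher order dissipative partial differential equations. Math. Phys. Electron. J. **4** (1998).

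[GSWZ] Guillod, J., G. Schneider, P. Wittwer, and D. Zimmermann: Nonlinear stability at the Eckhaus boundary. SIAM J. Math. Anal. **50**, 4699–4720 (2018).

[HRS] Haas, T., B. de Rijk, and G. Schneider: Modulation equations near the Eckhaus boundary: the KdV equation. arXiv:1808.06912 (2018).

[vH] van Harten, A.: Modulated modulation equations. In *Structure and Dynamics of Nonlinear Waves in Fluids (Hannover, 1994)*, World Scientific, 117–130 (1995).

[J] Janiaud, B., A. Pumir, D. Bensimon, V. Croquette, H. Richter, and L. Kramer: The Eckhaus instability for traveling waves. Physica D **55**, 269–286 (1992).

[JZ] Johnson, M., and K. Zumbrun: Nonlinear stability of spatially-periodic traveling-wave solutions of systems of reaction-diffusion equations. Ann. Inst. H. Poincaré Anal. Non Linéaire **28**, 471–483 (2011).

[M] Miura, R.M.: Korteweg-de Vries equation and generalizations. I. J. Math. Phys. **9**, 1202–1204 (1968).

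[MV] Merle, F., and L. Vega: $L^2$ stability of solitons for KdV equation. Int. Math. Res. Not., 735–753 (2003).

[dR] de Rijk, B.: Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations. arXiv:2205.04272 (2022).

[S] Schneider, G.: Diffusive stability of spatial periodic solutions of the Swift-Hohenberg equation. Comm. Math. Phys. **178**, 679–702 (1996).

[T] Tao, T.: Two remarks on the generalised Korteweg-de Vries equation. Discrete Contin. Dyn. Syst. **18**, 1–14 (2007).
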